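\documentclass{amsart}

\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Schw{\mathcal{S}}
\newcommand\cN{\mathcal{N}}
\newcommand\mm{\mathfrak{m}}
\newcommand\eps{\varepsilon}
\newcommand\loc{\mathrm{loc}}
\newcommand\ul{\mathrm{ul}}
\newcommand\wk{\rightharpoonup}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[On the scattering problem for DNLS in $L^2$]{On the scattering problem for the derivative\\ nonlinear Schr\"odinger equation in $L^2$}
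\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the long-time behavior of the derivative nonlinear Schr\"odinger equation on the line for arbitrary data in the scaling-critical space $L^2$. No decay, smoothness, smallness, or spectral hypothesis is made.

Our first result is modified scattering. Every solution contains a free Schr\"odinger wave with the Zakharov--Manakov profile, multiplied by a slowly varying gauge factor. The rest of its mass concentrates on a null set of velocities.

We then decide when a solution converges, in the $L^2$ norm, to the sum of this radiation and a family of solitons. This happens exactly when a certain spectral measure is absolutely continuous. The condition holds on a dense $G_\delta$ subset of $L^2$, but fails for some data of arbitrarily small mass.
\end{abstract}

\maketitle

\section{Introduction}

The derivative nonlinear Schr\"odinger equation
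\begin{equation}\label{DNLS}\tag{DNLS}
iq_t+q''+i\bigl(|q|^2q\bigr)'=0
\end{equation}
is a completely integrable model of Alfv\'en waves \cite{KN}. We pose it on the line. The mass $M(q)=\int|q|^2\,dx$ is preserved by the flow and by the scaling $q\mapsto\sqrt h\,q(h^2t,hx)$, which makes $L^2$ the natural phase space.

Killip, Ntekoume, and Vi\c{s}an \cite{KNV} asked whether the equation is well-posed in $L^2$, and they identified equicontinuity of orbits as the main obstacle. Both questions have since been answered.

\begin{theorem}[\cite{HKNV,HKV}]\label{T:known}
Data in the Schwartz class $\Schw$ lead to global Schwartz solutions, and the solution map extends continuously to $\R\times L^2\to L^2$. The orbits issuing from an $L^2$-bounded and equicontinuous subset of $\Schw$ form an $L^2$-bounded and equicontinuous set.
\end{theorem}

This paper is about what these solutions do as $t\to\infty$. A cubic nonlinearity is long-range in one dimension, so the radiation needs a phase correction. With this allowance, the customary expectation reads as follows.

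\begin{conj}\label{conj}
For every $q(0)\in L^2$ there are $q_+\in L^2$ and a real function $\Phi(t,x)$ so that $q(t)-e^{i\Phi}e^{it\partial^2}q_+$ approaches a sum of decoupled multisolitons in the $L^2$ norm as $t\to\infty$.
\end{conj}

We will construct the radiation for every datum and determine exactly which data obey the conjecture. Most do, but not all.

To state the results we need the Kaup--Newell spectral problem. Given $k$ in the upper half-plane $\C_+$, let $\lambda=\sqrt k$ lie in the first quadrant. The system
\begin{equation}\label{KN}
\psi'=\begin{bmatrix}-ik&\lambda q\\-\lambda\bar q&ik\end{bmatrix}\psi
\end{equation}
has Jost solutions $e^{-ikx}u$ and $e^{ikx}w$, normalized by $u\to e_1=(1,0)$ as $x\to-\infty$ and $w\to e_2=(0,1)$ as $x\to+\infty$. Their Wronskian $a(k;q)=\det(u,w)$ is conserved. For $k=i\kappa$ it is the perturbation determinant of \cite{KNV}; see \cite[\S3]{HKV}. We will see that $u$ and $w$ have boundary values at almost every $\xi\in\R$. There we write
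\begin{equation}\label{star}
\eps=\sgn\xi,\qquad z^*=(\bar z_2,-\eps\bar z_1),\qquad b(\xi;q)=\det(w^*,u)\big|_{x=0},
\end{equation}
and we have $|a|^2+\eps|b|^2=1$.

The solitary waves are indexed by $\Pi=\{k:0<\arg k\le\pi\}$. They are $e^{4i|k|^2t}Q_k(x+4t\Re k)$, where
\begin{equation}\label{Qk}
Q_k=\sqrt\rho\,\exp\Bigl(-2ix\Re k-\tfrac{3i}4\int_0^x\rho\Bigr),\qquad \rho=\frac{8(\Im k)^2}{|k|\cosh(4x\Im k)+\Re k}.
\end{equation}
Their mass is $4\arg k$. For $k<0$ one takes the limit $\rho=16|k|/(1+16k^2x^2)$. These are the algebraic solitons. They have $a\equiv1$, so the zeros of $a$ cannot be a complete list of the solitons in an $L^2$ solution. Our first theorem supplies the missing entries.

For a multiset $Z$ in $\Pi$, let $\mm(Z)=4\sum_{k\in Z}\arg k$. We identify multisets with their counting measures and give them the vague topology on $\Pi$.

\begin{theorem}\label{T:trace}
The zero set of $a(\cdot;q)$, $q\in\Schw$, extends to a continuous map $q\mapsto Z(q)$ from $L^2$ to multisets in $\Pi$. The nonreal points $k_j$ of $Z(q)$ are the zeros of $a$, and there is a positive measure $\mu_q$ on $\R\setminus\{0\}$ so that
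\begin{gather}
\log|a(k)|=\sum_j\log\Bigl|\frac{k-k_j}{k-\bar k_j}\Bigr|-\frac12\int\frac{\xi\,\Im k}{|k-\xi|^2}\,d\mu_q(\xi),\label{rep}\\
M(q)=\mm(Z(q))+\mu_q(\R).\label{trace}
\end{gather}
The singular part $\mu_q^s$ of $\mu_q$ is carried by $(0,\infty)$. Both $Z(q)$ and $\mu_q$ are conserved.
\end{theorem}

\begin{definition}
A function $Q\in L^2$ is a \emph{multisoliton} if $\mu_Q=0$.
\end{definition}

When $Z(Q)$ is finite, such a $Q$ is a classical reflectionless potential with rational Jost functions. When $Z(Q)=\{k\}$, it is $Q_k$ up to translation and phase. See Proposition~\ref{P:multi}.

Next we define the radiation. With $a$ and $b$ computed from $q(0)$, set
\begin{equation}\label{c}
\nu(\xi)=-\tfrac1\pi\log|a(\xi)|\qtq{and}c(\xi)=\frac{\sqrt\pi\,e^{\pi\nu/2+i\pi/4}\,a(\xi)}{\lambda\,b(\xi)\,\Gamma(i\nu)},
\end{equation}
with $c=0$ where $b=0$. Then $|c|^2=\nu/(2\xi)$. Let $D_p$ denote Weber's parabolic cylinder function, and put
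\begin{equation}\label{q+}
W(s)=e^{-\pi\nu/4-2is^2}D_{i\nu}\bigl((2-2i)s\bigr),\qquad
\hat q_+(-2\xi)=(1+i)\,c(\xi)\,\frac{W(i)}{\overline{W(i)}}.
\end{equation}
We will check that $W(i)\ne0$. Note that
\[
|\hat q_+(-2\xi)|^2=-\frac{\log|a(\xi)|}{\pi\xi},
\]
so that $\|q_+\|_{L^2}^2$ is the mass of the absolutely continuous part of $\mu_{q(0)}$. The phase correction is a gauge transformation, built from the determinant of the part of the solution lying to the right of $x$:
\begin{equation}\label{R}
\gamma(t,x)=\arg a\bigl(-\tfrac x{4t}+\tfrac i{\sqrt t};\,q(t)1_{(x,\infty)}\bigr),\qquad R(t)=e^{-2i\gamma(t,\cdot)}e^{it\partial^2}q_+ .
\end{equation}
Here $\arg0=0$.

\begin{theorem}[Modified scattering]\label{T:rad}
Let $q(0)\in L^2$, and let $\sigma$ be the image under $k\mapsto-4\Re k$ of the measure $\mu^s_{q(0)}+\sum_{k\in Z(q(0))}4\arg(k)\,\delta_k$. Then for all bounded continuous $\chi$,
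\begin{equation}\label{E:rad}
\lim_{t\to\infty}\int\chi(x/t)\,|q(t,x)-R(t,x)|^2\,dx=\int\chi\,d\sigma .
\end{equation}
The gauge is slowly varying: for each $y$, $e^{2i\gamma(t,vt+y\sqrt t)}-e^{2i\gamma(t,vt)}\to0$ locally in measure in $v$.
\end{theorem}

As $\sigma$ is singular, $q-R\to0$ in $L^2$ outside a set of velocities of arbitrarily small measure. In particular, the amplitude law of Zakharov--Manakov type,
\[
t\,|q(t,-4\xi t)|^2\longrightarrow-\frac{\log|a(\xi)|}{2\pi\xi}\qquad\text{in measure},
\]
holds for every square-integrable datum.

Our next result describes the remaining mass. We write $\|f\|_{\ul}=\sup_x\|f\|_{L^2([x,x+1])}$.

\begin{theorem}[Asymptotics in norm]\label{T:res}
Let $q(0)\in L^2$ and $t_n\to\infty$. Along a subsequence, there are at most countably many multisolitons $Q^j\ne0$, velocities $v_j\in\R$, and points $x_n^j$ with the following properties.
\begin{enumerate}
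\item[(i)] $Z(q(0))=\sum_jZ(Q^j)$, and $-4\Re k=v_j$ for all $k\in Z(Q^j)$.
\item[(ii)] $x_n^j/t_n\to v_j$, and $|x_n^j-x_n^l|\to\infty$ for $j\ne l$.
\item[(iii)] The remainder $r_n^J=q(t_n)-R(t_n)-\sum_{j\le J}Q^j(\cdot-x_n^j)$ satisfies
\[
\lim_{J\to\infty}\lim_{n\to\infty}\|r_n^J\|_{L^2}^2=\mu^s_{q(0)}(\R)\qtq{and}\lim_{J\to\infty}\limsup_{n\to\infty}\|r_n^J\|_{\ul}=0.
\]
\end{enumerate}
Conjecture~\ref{conj}, understood in the sense of such iterated limits, holds for $q(0)$ if and only if $\mu^s_{q(0)}=0$.
\end{theorem}

Subsequences enter only because solitons sharing a velocity can be grouped in more than one way.

\begin{corollary}\label{C:res}
Suppose $\mu^s_{q(0)}=0$ and the points $k_j$ of $Z(q(0))$ have distinct real parts. Then there are real $x_j(t)=-4t\Re k_j+o(t)$ and $\phi_j(t)$ so that
\[
\lim_{J\to\infty}\lim_{t\to\infty}\Bigl\|q(t)-R(t)-\sum_{j\le J}e^{i\phi_j(t)}Q_{k_j}(\cdot-x_j(t))\Bigr\|_{L^2}=0.
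\]
\end{corollary}

\begin{theorem}\label{T:ex}
The set $\{q:\mu_q^s=0\}$ is a dense $G_\delta$ subset of $L^2$ containing all compactly supported functions. However, for every $m>0$ there is $q\in L^2$ with $Z(q)=\emptyset$ and $\mu_q=m\delta_1$.
\end{theorem}

The solutions with these last data are neither solitons nor radiation. They tend to zero in $\|\cdot\|_{\ul}$, yet all their mass stays within $o(t)$ of the ray $x=-4t$. Thus Conjecture~\ref{conj} fails at every mass.

We obtain no rates of convergence. We also do not reduce $\gamma$ to a function of the scattering data alone; it takes the place of the logarithmic phase in the classical formulas. Negative times are covered by the symmetry $q(t,x)\mapsto\bar q(-t,-x)$.

The proof of Theorem~\ref{T:rad} uses no contour deformation, since the scattering data have no regularity. Instead, we magnify by $\sqrt t$ about a point $\xi$ where $a$ and $b$ are approximately continuous. In the limit they become constant, and a Liouville argument identifies the weak limit of the solution (Section~\ref{S:rad}). To pass from weak to strong convergence, we must account for all the mass. This is done by the trace formula (Section~\ref{S:spec}) and by showing that each part of the spectrum travels at its own speed (Section~\ref{S:trans}).

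We now turn to earlier work. The asymptotic formula for cubic NLS was found by Zakharov and Manakov \cite{ZM}. The parabolic cylinder model is due to Its \cite{Its}, and the nonlinear steepest descent method to Deift and Zhou \cite{DZ}. For cubic NLS with data in $H^{1,1}$, see \cite{DZ2} in the defocusing case and \cite{BJM} for generic data in the focusing case. Without spatial decay, Ifrim and Tataru \cite{IT} obtained global space-time bounds for small solutions of defocusing cubic equations.

For \eqref{DNLS}, modified wave operators and modified scattering for small localized solutions go back to \cite{HO,HN}. Soliton-free asymptotics were derived by inverse scattering in \cite{KV,LPS}. The result closest to ours is that of Jenkins, Liu, Perry, and Sulem \cite{JLPS}. They proved soliton resolution, with explicit phases and rates, for data in the weighted space $H^{2,2}$ for which $a$ has finitely many zeros, all simple and nonreal. These hypotheses exclude algebraic solitons and force $\mu^s=0$. For $L^2$ data, orbital stability of a single nonalgebraic soliton was shown in \cite{YFL}; the algebraic soliton was treated in $H^1$ in \cite{SWY}. Recent work on soliton resolution for other integrable models includes \cite{GGM,TZ}; the argument of \cite{GGM} rests on an explicit solution formula.

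Several of our tools are borrowed. The insight that the argument of $a$ remembers zeros lost to the negative axis comes from Bahouri--Perelman \cite{BP} and Harrop-Griffiths--Killip--Vi\c{s}an \cite{HKV}. Factoring $a$ along a profile decomposition also appears in \cite{BP}, and potentials with $a\equiv1$ are studied in \cite{BP2}, which proves global well-posedness in $H^1$ on the circle. Our handling of boundary values, and the functions of positive real part in Sections~\ref{S:rad} and~\ref{S:trans}, adapt the $L^2$ theory of the nonlinear Fourier transform of Tao and Thiele \cite{TT}. The example in Theorem~\ref{T:ex} is modeled on the rogue waves of infinite order of Bilman, Ling, and Miller \cite{BLM}.

\section{Preliminaries}\label{S:pre}

We use $\hat f(\eta)=(2\pi)^{-1/2}\int e^{-i\eta x}f(x)\,dx$ and the Euclidean norm on $\C^2$. A \emph{half-disc at $\xi\in\R$} is the intersection of $\C_+$ with a disc centered at $\xi$. Standard facts on Hardy spaces and Blaschke products may be found in \cite{Garnett}. One that we use repeatedly is this: if holomorphic functions converge locally uniformly in a half-disc and are uniformly bounded in $L^2$ on horizontal segments, then their boundary values converge weakly in $L^2_\loc$.

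Written out, the equations for the Jost functions are
\begin{equation}\label{uw}
\begin{aligned}
u_1'&=\lambda qu_2,& u_2'&=2iku_2-\lambda\bar qu_1,\\
w_1'&=-2ikw_1+\lambda qw_2,\qquad& w_2'&=-\lambda\bar qw_1.
\end{aligned}
\end{equation}
Thus $u_1(x)=1-k\iint_{y<z<x}q(z)e^{2ik(z-y)}\bar q(y)u_1(y)\,dy\,dz$. For $q\in L^2$ and $k\in\C_+$, this is solved by contraction near $-\infty$. The solution is holomorphic in $k$ and continuous in $q$. The reflection $q(x)\mapsto\bar q(-x)$ preserves $a$ and exchanges $(u_1,u_2)$ with $(w_2,w_1)$, so every statement about $u$ has a counterpart for $w$. Clearly
\[
u_1(x;k)=a(k;q1_{(-\infty,x)})\qtq{and}w_2(x;k)=a(k;q1_{(x,\infty)}).
\]
From \eqref{uw},
\[
(|u|^2)'\le-4\Im k\,|u_2|^2+4\Im\lambda\,|qu_1u_2|\le\tfrac{(\Im\lambda)^2}{\Im k}|q|^2|u|^2,
\]
and so
\begin{equation}\label{bound}
|u|,\,|w|\le\exp\bigl(\tfrac14M(q)\tan(\tfrac12\arg k)\bigr).
\end{equation}
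If $q\in L^1\cap L^2$, then $u$ and $w$ extend continuously to real $k$, where
\begin{equation}\label{unit}
|u_1|^2+\eps|u_2|^2=1=|w_2|^2+\eps|w_1|^2.
\end{equation}

For a Schwartz solution of \eqref{DNLS}, the system \eqref{KN} is compatible with
\[
\psi_t=\begin{bmatrix}-2ik^2+ik|q|^2&\lambda(2kq-|q|^2q+iq')\\-\lambda(2k\bar q-|q|^2\bar q-i\bar q')&2ik^2-ik|q|^2\end{bmatrix}\psi,
\]
and both are solved by $e^{-i\theta}u$ and $e^{i\theta}w$, where $\theta=kx+2k^2t$; see \cite{KN}. Let $T$ be the transfer matrix from $(0,y)$ to $(t,x)$. It is entire in $\lambda$ and has determinant one. For real $k$ it preserves $|z_1|^2+\eps|z_2|^2$ and commutes with $z\mapsto z^*$. Write $u^\circ,w^\circ$ for the Jost functions at $(0,y)$ and $\vartheta=\theta-ky$. Expanding $z\in\C^2$ in the basis $u^\circ,w^\circ$ gives
\begin{equation}\label{T}
a\,e^{i\vartheta}Tz=\det(z,w^\circ)\,u-e^{2i\vartheta}\det(z,u^\circ)\,w .
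\end{equation}

We quote two facts about $a$. First, for $q\in\Schw$ there is a positive measure $\mu$ on $\R\setminus\{0\}$ so that
\begin{equation}\label{Strace}
\begin{gathered}
a(k)=\prod_j\frac{\bar k_j}{k_j}\,\frac{k-k_j}{k-\bar k_j}\cdot\exp\Bigl(-\frac i2\int\frac{k\,d\mu(\xi)}{k-\xi}\Bigr),\\
M(q)=4\sum_j\arg k_j+\mu(\R).
\end{gathered}
\end{equation}
This is \cite[Proposition~4.2]{HKV}, with the measure multiplied by $2/\pi$. Second, by \cite[Proposition~2.3]{HKV},
\begin{equation}\label{ends}
\lim_{\kappa\to0}a(i\kappa;q)=1\qtq{and}\lim_{\kappa\to\infty}a(i\kappa;q)=e^{-iM(q)/2},
\end{equation}
uniformly on $L^2$-precompact sets.

Let $\cN$ be the class of holomorphic $h\not\equiv0$ on $\C_+$ that satisfy \eqref{rep}, with their own zeros $k_j$ and a positive measure $\mu_h$ on $\R\setminus\{0\}$, and for which
\[
\|h\|:=4\sum\arg k_j+\mu_h(\R)<\infty.
\]
Integrating the kernels in \eqref{rep} shows that
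\begin{equation}\label{area}
\iint_K\bigl|\log|h|\bigr|\lesssim_K\|h\|\qquad\text{for bounded }K\subset\C_+.
\end{equation}
The boundary behavior of Poisson integrals and Blaschke products gives
\begin{equation}\label{vague}
\log|h(\xi+i\delta)|\,d\xi\to-\tfrac\pi2\,\xi\,d\mu_h(\xi)\qquad\text{vaguely as }\delta\downarrow0.
\end{equation}
In particular, $\mu_{gh}=\mu_g+\mu_h$. By Fatou's theorem, the absolutely continuous part of $\mu_h$ has density $-2\log|h(\xi)|/(\pi\xi)$.

The multisets with $\mm(Z)\le M$ form a compact metrizable space. Hence the hypotheses of the next lemma can always be met along a subsequence.

\begin{lemma}\label{L:closed}
Let $h_n\in\cN$ with $\|h_n\|$ bounded. Suppose $h_n\to h$ locally uniformly and the zero sets of $h_n$ converge to $Z$. Then $h\in\cN$, its zeros are $Z\cap\C_+$, and
\[
\mm(Z)+\mu_h(\R)\le\liminf\|h_n\|.
\]
Equality holds if the measures $\mu_{h_n}+\sum_{h_n(z)=0}4\arg(z)\delta_z$ are tight in $\overline{\C_+}\setminus\{0\}$.
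\end{lemma}

\begin{proof}
Pass to vague limits $\mu_{h_n}\to\mu'$ and $\sum4\arg(z)\delta_z\to\mu''$ on $\overline{\C_+}\setminus\{0\}$, and fix $k\notin Z$. The kernel $(4\arg z)^{-1}\log|\frac{k-z}{k-\bar z}|$ extends continuously to real $z$. It vanishes for $z<0$ and equals $-\frac12z\Im k/|k-z|^2$ for $z>0$. Both kernels in \eqref{rep} vanish at $0$ and $\infty$. So \eqref{rep} passes to the limit with $\mu_h=\mu'+\mu''|_{(0,\infty)}$, while $\mu''(\Pi)=\mm(Z)$.
\end{proof}

By \eqref{Strace} and density, $a(\cdot;q)\in\cN$ and $\|a\|\le M(q)$ for every $q\in L^2$. We define $\mu_q=\mu_a$.

\begin{lemma}\label{L:weak}
Suppose $q_n\wk\varphi$ in $L^2$. Along a subsequence, there are $a_-,a_+\in\cN$ so that
\[
u_n\to a_-u_\varphi,\qquad w_n\to a_+w_\varphi,\qquad a(\cdot;q_n)\to a_-\,a(\cdot;\varphi)\,a_+,
\]
locally uniformly in $(x,k)\in\R\times\C_+$.
\end{lemma}

\begin{proof}
By \eqref{uw} and \eqref{bound}, a subsequence of $u_n$ converges to a solution $u_\infty$ for the potential $\varphi$ that is bounded in $x$. The Wronskian $e^{-2ikx}\det(u_\infty,u_\varphi)$ vanishes at $-\infty$, so $u_\infty=a_-(k)u_\varphi$. Since $a_-=\lim_{x\to-\infty}\lim_nu_{n,1}(x)$, Lemma~\ref{L:closed} gives $a_-\in\cN$. The same argument applies to $w_n$.
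\end{proof}

The bound \eqref{bound} degenerates at the negative axis. The following lemma, in the spirit of \cite[\S9]{FS}, compensates for this.

\begin{lemma}\label{L:sub}
Let $K$ be a compact subset of an open set $\Omega\subset\C$.
\begin{enumerate}
\item[(i)] If $s\ge0$ is subharmonic in $\Omega$, then $\sup_Ks\lesssim(\iint_\Omega\sqrt s)^2$.
\item[(ii)] Let $F$ be holomorphic on $\Omega\cap\C_+$ with values in $\C^2$, and continuous up to $\Omega\cap\R$, where $|F|\le1$. Then $|F(k)|\le e^{C\Im k}$ on $K\cap\C_+$, with $C\lesssim(\iint_{\Omega\cap\C_+}\sqrt{\log^+|F|})^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
On concentric discs, the mean value inequality gives
\[
\sup_{D_r}s\le\frac{C}{(r'-r)^2}\Bigl(\sup_{D_{r'}}s\Bigr)^{1/2}\iint\sqrt s.
\]
Iterating over geometrically converging radii proves (i). For (ii), extend $\log^+|F|$ by zero below the axis. The extension is subharmonic, so it is locally bounded by (i). Now compare with the harmonic measure of the arc of a half-disc, which is $O(\Im k)$ near the center.
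\end{proof}

In the next lemma, $B$ is the Blaschke product over those zeros of $u_1(x;\cdot)$ with $\Re k\le0$. There are at most $M(q)/2\pi$ of them. Note that $|B(k)|\ge e^{-C\Im k}$ on bounded sets at a fixed distance from these zeros.

\begin{lemma}\label{L:Schur}
Let $K$ be a compact subset of $\{\Re k<0\}$. If $M(q)\le M$, then
\begin{equation}\label{Schur}
|B|\,\frac{\sqrt{1+|u_2|^2}}{|u_1|}\le e^{C\Im k}\quad\text{on }K\cap\C_+,\qquad C=C(K,M).
\end{equation}
If $q_n\wk0$, then at $x=0$ we have $|B_nu_{n,2}/u_{n,1}|\le e^{-C_n\Im k}$ on $K\cap\C_+$, with $C_n\to\infty$.
\end{lemma}

\begin{proof}
For $q\in L^1\cap L^2$, apply Lemma~\ref{L:sub} to $B\cdot(1,u_2)/u_1$, using \eqref{bound}, \eqref{unit}, and \eqref{area}. The general case follows by approximation, because any limit of the approximating Blaschke products divides $B$.

If $q_n\wk0$, then $e^{iCk}B_nu_{n,2}/u_{n,1}$ is bounded by one on a larger rectangle resting on the axis. By Lemma~\ref{L:weak} it tends to zero locally uniformly there. The two-constants theorem gives the second claim.
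\end{proof}

\begin{lemma}\label{L:bv}
For $q\in L^2$, the functions $u(x;\cdot)$ and $w(x;\cdot)$ have nontangential limits almost everywhere. These satisfy \eqref{unit} and depend continuously on $q$, locally in measure. The measure $\mu_q$ is absolutely continuous on $(-\infty,0)$. Finally, every $L^2$ solution satisfies
\begin{equation}\label{jump}
u(t,x;\xi)=a(\xi)\,w^*(t,x;\xi)+b(\xi)\,e^{2i\theta}\,w(t,x;\xi)\qquad\text{for a.e. }\xi,
\end{equation}
where $a,b$ are those of $q(0)$, and $|a|^2+\eps|b|^2=1$.
\end{lemma}

\begin{proof}
Take $x$ so negative that the mass to its left is less than $2\pi$; then $B=1$. Put $X=u$ near the positive axis and $X=(1,u_2)/u_1$ near the negative axis. By \eqref{bound} and \eqref{Schur}, $|X|\le e^{C\Im k}$ locally. So $X$ has boundary values of norm at most one, and $u$ has boundary values. Other values of $x$ are reached by transfer matrices, which are entire in $\lambda$ and continuous in $q$.

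As $x\to-\infty$ we have $X\to e_1$ in $\C_+$. The convergence is thus weak on the axis, and it is strong in $L^2_\loc$ because $|X|\le1$. Since $|u_1|^2+\eps|u_2|^2$ does not depend on $x$, this proves \eqref{unit}, that is, $|X|=1$ a.e. If now $q_n\to q$, then $X_n\to X$ weakly on the axis with equal norms, hence strongly. This proves continuity.

Near a compact subset of the negative axis, \eqref{Schur} gives $|a|\le C_L|u_1(-L)|\,|w_2(L)|$ for $L$ large. By \eqref{vague}, the singular part of $\mu_q$ there has mass at most $\int_{|x|>L}|q|^2$, so it vanishes.

As $\det(w^*,w)=1$, we have $u=aw^*+\det(w^*,u)w$. For Schwartz solutions, $e^{-2i\theta}\det(w^*,u)$ is a Wronskian and so is constant in $(t,x)$. This gives \eqref{jump}, which extends by continuity. The last identity follows from \eqref{unit}.
\end{proof}

\section{The soliton spectrum in $L^2$}\label{S:spec}

In this section we prove Theorem~\ref{T:trace} and show that $Z$ is additive over profiles. To begin, we define $Z(q)$ only for $q\in L^1\cap L^2$, as the zero set of $a$ in $\C_+$, and we prove the next two lemmas for such potentials.

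\begin{lemma}\label{L:add}
Let $q_n$ be bounded in $L^2$ and $q_n^\pm=q_n1_{\{\pm x>0\}}$. Suppose that $Z(q_n^\pm)\to Z_\pm$ and that one of the sequences $q_n^\pm$ converges weakly to zero. Then $Z(q_n)\to Z_-+Z_+$.
\end{lemma}

\begin{proof}
At $x=0$ we have $a=u_1w_2-u_2w_1$, where $u$ depends only on $q_n^-$ and $w$ only on $q_n^+$. By Lemma~\ref{L:weak}, $u_2w_1\to0$ in $\C_+$, and Hurwitz's theorem gives the claim there.

Let $D$ be a small half-disc at $\xi<0$ whose closed arc avoids $Z_\pm$. By Lemma~\ref{L:Schur}, on this arc
\[
|u_2w_1|\le e^{(C-C_n)\Im k}|u_1w_2|.
\]
On the diameter, $|u_2w_1|<|u_1w_2|$ by \eqref{unit}. For large $n$, Rouch\'e's theorem shows that $a$ and $u_1w_2$ have equally many zeros in $D$.
\end{proof}

\begin{lemma}\label{L:conc}
If $k\in Z(q)$ and $M(q)\le M$, then
\[
\sup_{|I|=1/|k|}\ |k|^{1/2}\int_I|q|\,dx\gtrsim_M\sin(\tfrac12\arg k),
\]
where $I$ ranges over intervals.
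\end{lemma}

\begin{proof}
There is an exponentially decaying solution $\psi$ of \eqref{KN}. Integrating
\[
(|\psi_1|^2-|\psi_2|^2)'=4\Re\lambda\,\bigl[\Im\lambda\,|\psi|^2+\Re(q\psi_2\bar\psi_1)\bigr]
\]
gives $\Im\lambda\int|\psi|^2\le\frac12\int|q||\psi|^2$. The same inequality must then hold on some interval of length $1/|k|$. On that interval $\max|\psi|\le e^{1+\sqrt M}\min|\psi|$, by Gronwall's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:trace}]
Fix $q\in L^2$ and choose $L_j\to\infty$ so that $Z(q1_{[-L_j,L_j]})$ converges to some $Z$. Suppose $q_n\in L^1\cap L^2$ converge to $q$ in $L^2$ and $Z(q_n)\to Z'$. For potentials supported in $[-L,L]$, the function $a$ is entire, depends continuously on the potential, and has no zeros on the negative axis. So we may pick $n_j\to\infty$ with $Z(q_{n_j}1_{[-L_j,L_j]})\to Z$. The two tails of $q_{n_j}$ tend to zero in $L^2$. Applying Lemma~\ref{L:add} at $\pm L_j$, we find $Z'=Z$.

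Thus $Z(q_n)\to Z$ for every approximating sequence, and $Z(q):=Z$ is a continuous extension. It follows that $Z$ is conserved, and that Lemmas~\ref{L:add} and~\ref{L:conc} hold for all $L^2$ potentials.

In view of Lemmas~\ref{L:closed} and~\ref{L:bv}, only \eqref{trace} remains. Take $q_n\in\Schw$ converging to $q$, with zeros $k_j$ and measures $\mu_n$. We must check the tightness required by Lemma~\ref{L:closed}. The left side in Lemma~\ref{L:conc} tends to zero as $|k|\to0$ or $\infty$, uniformly on precompact sets. So the zeros with $\arg k_j\ge\frac\pi4$, which are bounded in number, stay in a fixed annulus. By \eqref{Strace}, the argument of $a$ decreases between $i\kappa$ and $i\infty$ by
\[
\sum_{\arg k_j<\pi/4}\arg\bigl(1+\tfrac{k_j^2}{\kappa^2}\bigr)+\frac12\int\frac{\xi^2\,d\mu_n(\xi)}{\kappa^2+\xi^2}+O(\kappa^{-2}).
\]
By \eqref{ends}, this tends to zero as $\kappa\to\infty$, uniformly in $n$. Each summand is positive, and it is at least $\arg k_j$ when $|k_j|\ge\kappa$. This gives tightness at infinity. The decrease between $0$ and $i\kappa$ is given by the same formula with $k_j/\kappa$, $\xi/\kappa$, and $\kappa^{-2}$ replaced by $\kappa/\bar k_j$, $\kappa/\xi$, and $\kappa^2$. This gives tightness at zero.
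\end{proof}

We say that a bounded sequence $f_n$ in $L^2$ has \emph{profiles} $(\varphi^j,x_n^j)$ if $|x_n^j-x_n^l|\to\infty$ for $j\ne l$, if $f_n(\cdot+x_n^j)\to\varphi^j\ne0$ in $L^2_\loc$, and if
\begin{equation}\label{prof}
\lim_{J\to\infty}\limsup_{n\to\infty}\Bigl\|f_n-\sum_{j\le J}\varphi^j(\cdot-x_n^j)\Bigr\|_{\ul}=0.
\end{equation}
Every bounded equicontinuous sequence has a subsequence with profiles. Indeed, its translates are precompact in $L^2_\loc$, so one may repeatedly extract a limit where the remainder has nearly maximal local norm. The masses decouple, so $\sum M(\varphi^j)<\infty$, and \eqref{prof} follows.

\begin{proposition}\label{P:prof}
If $f_n$ has profiles $(\varphi^j,x_n^j)$, then $Z(f_n)\to\sum_jZ(\varphi^j)$.
\end{proposition}

\begin{proof}
Fix $J$. Let $L_n\to\infty$ so slowly that the intervals $|x-x_n^j|\le2L_n$, $j\le J$, are disjoint and $f_n-\varphi^j(\cdot-x_n^j)\to0$ in $L^2$ on each. Cut $f_n$ at the points $x_n^j\pm L_n$. It tends to zero locally around each cut, so Lemma~\ref{L:add} applies there. Of the resulting pieces, $J$ converge in $L^2$ to the $\varphi^j$ after translation. By \eqref{prof} and Lemma~\ref{L:conc}, the others contribute no points to a given compact subset of $\Pi$, once $J$ and then $n$ are large.
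\end{proof}

\begin{proposition}\label{P:multi}
Let $Q$ be a multisoliton with $Z(Q)=\{k_1,\dots,k_N\}$, and let $p(k)=\prod(k-\bar k_j)$. Then $pu_1$ and $pu_2/\lambda$ are polynomials in $k$, of degrees at most $N$ and $N-1$. If $N=1$, then $Q=Q_{k_1}$ up to translation and phase.
\end{proposition}

\begin{proof}
Here $a$ is a finite Blaschke product, so $b=0$ and $u=aw^*$ on $\R$. For $\Im k<0$, set
\[
u_1(k)=a(k)\,\overline{w_2(\bar k)}\qtq{and}(u_2/\lambda)(k)=-a(k)\,\overline{(w_1/\lambda)(\bar k)}.
\]
This continues $u_1$ and $u_2/\lambda$ holomorphically across the positive axis, near which they are bounded. By \eqref{Schur}, it continues $1/u_1$ and $u_2/u_1$ holomorphically across the negative axis, so $u$ is meromorphic there.

Suppose $u$ has a pole of order $l$ at $\xi<0$. The order does not depend on $x$, and by \eqref{unit} the function $(k-\xi)^lu_1$ has no real zeros near $\xi$. By \eqref{bound} and Lemma~\ref{L:sub}(i), this function is bounded near $\xi$ uniformly in $x$. Hence it converges to $(k-\xi)^la(k)$ as $x\to+\infty$, and so has $l$ zeros tending to $\xi$. They lie in $\C_+$, because $w_2$ has no zeros in the second quadrant for large $x$. As $Z(Q1_{(-\infty,x)})\to Z(Q)$, the point $\xi$ has multiplicity at least $l$ in $Z(Q)$.

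Thus $pu_1$ and $pu_2/\lambda$ are holomorphic on $\C\setminus\{0\}$. Applying \eqref{bound} and Lemma~\ref{L:sub}(i) on dyadic annuli shows that $|u|$ is bounded near $0$ and $\infty$. This proves the first claim.

For $N=1$, equating coefficients in \eqref{uw} gives $pu_1=\alpha k-\bar k_1$ and $pu_2=\lambda\beta$, with
\[
\alpha'=Q\beta,\qquad2i\beta=\bar Q\alpha,\qquad\beta'=\bar k_1\bar Q,\qquad\alpha(-\infty)=1.
\]
Put $\rho=|Q|^2$ and $\zeta=k_1\alpha=k_1\exp(-\frac i2\int_{-\infty}^x\rho)$. Then $Q'=-i(\frac12\rho+2\zeta)Q$. So $\rho'=4\rho\Im\zeta=8\Re\zeta'$, whence $\rho=8\Re(\zeta-k_1)$. Therefore
\[
(\rho')^2=16\rho^2\bigl[|k_1|^2-(\tfrac18\rho+\Re k_1)^2\bigr]\qtq{and}(\arg Q)'=-2\Re k_1-\tfrac34\rho,
\]
which integrate to \eqref{Qk}.
\end{proof}

\section{The radiation}\label{S:rad}

Here we identify the weak limit of the solution on the scale $\sqrt t$ around a typical ray. Fix $\xi\ne0$ and numbers $a_0\ne0$, $b_0$ with $|a_0|^2+\eps|b_0|^2=1$. Define $\nu$, $c$, and $W$ from them by \eqref{c} and \eqref{q+}, with $\lambda=\sqrt\xi$. The limiting problem is to find a potential $p(y)$ and functions $u,w$ of $(y,\zeta)\in\R\times\C_+$, holomorphic in $\zeta$, so that
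\begin{gather}
\text{\eqref{uw} holds with $(x,k,q)$ replaced by $(y,\zeta,p)$ and $\lambda$ held fixed},\label{M1}\\
\det(u,w)=a_0,\qquad u=a_0w^*+b_0e^{2i(\zeta y+2\zeta^2)}w\quad\text{for a.e. }\zeta\in\R.\label{M2}
\end{gather}
One solution is the model of \cite{Its,DZ}, which we verify in our normalization.

\begin{lemma}\label{L:model}
For $p=ce^{iy^2/4}$, there is a bounded solution $u^m,w^m$ of \eqref{M1}--\eqref{M2} with $w_2^m=W(\zeta+\frac y4)$. Moreover, $W(i)\ne0$.
\end{lemma}

\begin{proof}
If $b_0=0$, then $W\equiv1$ and we take $u^m=a_0e_1$, $w^m=e_2$. Otherwise, we use the following properties of Weber functions \cite[\S\S12.2, 12.8, 12.9]{DLMF}. We have $W''+8isW'+8\nu W=0$. Both $W$ and $W'$ are bounded on $\Im s\ge0$. Along each ray with $0\le\arg s<\pi$, $W'\to0$ and $|W|\to e^{-\nu\arg s}$. Lastly,
\[
W(0)W'(0)=-2\sqrt\pi\,e^{-\pi\nu/2-i\pi/4}/\Gamma(-i\nu).
\]
Let $s=\zeta+\frac y4$, $V(s)=\overline{W(-\bar s)}$, and $\omega=a_0/|a_0|$. As $\nu=2\xi|c|^2$, the functions
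\[
u^m=\omega\Bigl(V(s),\ \frac{e^{-iy^2/4}V'(s)}{4\lambda c}\Bigr),\qquad w^m=\Bigl(-\frac{e^{iy^2/4}W'(s)}{4\lambda\bar c},\ W(s)\Bigr)
\]
solve \eqref{M1}. Their determinant depends only on $s$ and is independent of $y$. Letting $s\to i\infty$, we see that it equals $\omega e^{-\pi\nu}=a_0$.

For real $\zeta$, letting $y\to+\infty$ gives $\det(w^{m*},w^m)=1$. The function $\det(w^{m*},u^m)$ is $e^{-iy^2/4}$ times a function of $s$, and its dependence on $y$ is through the factor $e^{2i\zeta y}$. So it is a constant multiple of $e^{2i(\zeta y+2\zeta^2)}$. Its value at the origin is $-\omega\overline{W(0)W'(0)}/(2\lambda c)=b_0$. This proves \eqref{M2}.

Now let $\psi=e^{-y}w^m(y;i)$ and $K=\lambda p\psi_2\bar\psi_1$. Then
\[
\Im K'=\tfrac y2\Re K=\tfrac y4(|\psi_1|^2)'-\tfrac y2|\psi_1|^2.
\]
Hence $\Im K(0)=\int_0^\infty(\frac14+\frac y2)|\psi_1|^2\,dy>0$, and so $W(i)=\psi_2(0)\ne0$.
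\end{proof}

\begin{lemma}[Rigidity]\label{L:rigid}
Let $p\in L^2_\loc$ and let $u,w$ solve \eqref{M1}--\eqref{M2}. Suppose that for each $y$, the function $|u|^2+|w|^2$ has a harmonic majorant on $\C_+$. Then for some $\phi\in\R$,
\[
p=e^{2i\phi}ce^{iy^2/4}\qtq{and}w_2=e^{-i\phi}W(\zeta+\tfrac y4).
\]
\end{lemma}

\begin{proof}
The matrix $E=[u,w][u^m,w^m]^{-1}$ has determinant one. After mapping $\C_+$ to the disc, its entries lie in the Hardy space $H^2$. By \eqref{M2}, on the boundary $E$ sends $w^m$ to $w$ and $w^{m*}$ to $w^*$. So it commutes with $z\mapsto z^*$, which means that $E_{11}=\bar E_{22}$ and $E_{21}=-\eps\bar E_{12}$. An $H^2$ function whose conjugate lies in $H^2$ is constant. Thus $E$ does not depend on $\zeta$.

By \eqref{M1},
\[
\partial_yE=-i\zeta\bigl[\operatorname{diag}(1,-1),E\bigr]+PE-EP^m,
\]
where $P$ and $P^m$ are the off-diagonal potential matrices. The coefficient of $\zeta$ must vanish, so $E$ is diagonal. Separating diagonal from off-diagonal entries gives $\partial_yE=0$ and $PE=EP^m$. Hence $E=\operatorname{diag}(e^{i\phi},e^{-i\phi})$, and the lemma follows.
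\end{proof}

Now fix an $L^2$ solution $q$. With $v=-4\xi$, define
\[
P_t(v)=\sqrt t\,e^{-itv^2/4}e^{2i\gamma(t,vt)}q(t,vt)\qtq{and}A(v)=c(\xi)\,W(i)\big/\overline{W(i)}.
\]
Then $\|P_t\|_{L^2}^2=M(q)$, and $|A|^2\,dv$ is the image of the absolutely continuous part of $\mu_{q(0)}$.

Call $\xi\ne0$ \emph{regular} if it lies outside $Z(q(0))$, if $a$ has a nonzero nontangential limit $a_0$ there, and if the boundary functions $a$ and $b$ are approximately continuous there, with values $a_0$ and $b_0$. Almost every $\xi$ is regular.

\begin{proposition}\label{P:local}
Let $\xi$ be regular, $v=-4\xi$, and $t_n\to\infty$. Suppose the functions $y\mapsto P_{t_n}(v+y/\sqrt{t_n})$ are bounded in $L^2_\loc$. Then they converge weakly to the constant $A(v)$. Moreover, $e^{2i\gamma(t_n,vt_n+y\sqrt{t_n})}-e^{2i\gamma(t_n,vt_n)}\to0$ for each $y$.
\end{proposition}

\begin{proof}
We may pass to subsequences freely. Write $t=t_n$, $x=vt+y\sqrt t$, $k=\xi+\zeta/\sqrt t$, and $\chi=2\xi x+4\xi^2t$. Define
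\[
p_n(y)=\sqrt t\,e^{i\chi}q(t,x),\qquad u_n(y;\zeta)=(u_1,e^{-i\chi}u_2),\qquad w_n(y;\zeta)=(e^{i\chi}w_1,w_2),
\]
with the Jost functions evaluated at $(t,x;k)$. These satisfy \eqref{M1} with $\lambda=\sqrt k$. By \eqref{jump}, they satisfy \eqref{M2} with $a(k),b(k)$ in place of $a_0,b_0$. As functions of $\zeta$, $a(k)\to a_0$ locally uniformly on $\C_+$, while $a(k)\to a_0$ and $b(k)\to b_0$ locally in measure on $\R$. We may assume that $p_n\wk p$ in $L^2_\loc$. We claim that $u_n,w_n$ converge locally uniformly to a pair satisfying the hypotheses of Lemma~\ref{L:rigid}.

\emph{Case $\xi>0$.} By \eqref{bound}, $|u_n|,|w_n|\le1+o(1)$ for bounded $\zeta$. So they converge locally uniformly to a bounded solution of \eqref{M1}, and their boundary values converge weakly. As $|a|,|b|\le1$ on the positive axis, \eqref{M2} passes to the limit.

\emph{Case $\xi<0$.} Put $m_-=u_{n,2}/u_{n,1}$ and $m_+=w_{n,1}/w_{n,2}$. For bounded $y_n$, the translates $q(t_n,\cdot+vt_n+y_n\sqrt{t_n})$ converge weakly to zero. Since $\xi\notin Z(q(0))$, Lemma~\ref{L:add} shows that for large $n$ and bounded $y$, the functions $u_1$ and $w_2$ have no zeros for $k$ in a fixed half-disc at $\xi$. On a smaller half-disc, Lemma~\ref{L:Schur} then gives
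\[
|u_1|^{-2}+|m_-|^2\le e^{2C\Im k}\qtq{and}|m_-|^2\le e^{-4C\Im k},
\]
and likewise for $w$. When $\Im k$ is small, $e^{2C\Im k}-1\le1-e^{-4C\Im k}$. So on a fixed half-disc,
\[
|u_1|^{-2}\le2(1-|m_-|^2)\qtq{and}|w_2|^{-2}\le2(1-|m_+|^2).
\]
As $a=u_1w_2(1-m_-m_+)$, we deduce that
\begin{equation}\label{major}
\Bigl|\frac{u_n}a\Bigr|^2+\Bigl|\frac{w_n}a\Bigr|^2\le8\,\frac{1-|m_-m_+|^2}{|1-m_-m_+|^2}=8\Re\frac{1+m_-m_+}{1-m_-m_+}.
\end{equation}
The right side is positive and harmonic on half-discs in $\zeta$ that exhaust $\C_+$.

We next bound it at one point. We have $m_-'=2i\zeta m_--\lambda(\bar p_n+p_nm_-^2)$ and $|m_-|\le1$. Integrating over $[y-1,y]$ gives
\[
|m_-(y;i\eta)|\le e^{-2\eta}+C\eta^{-1/2}\|p_n\|_{L^2([y-1,y])}.
\]
This is at most $\frac12$ for a fixed large $\eta$.

By Harnack's inequality, the right side of \eqref{major} therefore converges, along a subsequence, to a positive harmonic function on $\C_+$. Its integrals over bounded horizontal segments are bounded uniformly in $n$ and in the height. So $u_n$ and $w_n$ converge locally uniformly, the limits have harmonic majorants, and the boundary values of $u_n/a$ and $w_n/a$ converge weakly in $L^2_\loc$. On the axis,
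\[
\frac{u_n}a-\bar a_0\Bigl(\frac{w_n}a\Bigr)^*-b_0e^{2i(\zeta y+2\zeta^2)}\frac{w_n}a
=(\bar a-\bar a_0)\Bigl(\frac{w_n}a\Bigr)^*+(b-b_0)e^{2i(\zeta y+2\zeta^2)}\frac{w_n}a.
\]
The left side is bounded in $L^2_\loc$ and the right side tends to zero locally in measure. So the weak limit is zero, which is \eqref{M2}. This proves the claim.

Now apply Lemma~\ref{L:rigid}. The point $k=-\frac x{4t}+\frac i{\sqrt t}$ corresponds to $\zeta=i-\frac y4$, so
\[
e^{2i\gamma(t,x)}\to e^{-2i\phi}\,W(i)\big/\overline{W(i)}
\]
locally uniformly in $y$. As $P_t(v+y/\sqrt t)=e^{2i\gamma(t,x)}e^{-iy^2/4}p_n(y)$, the unknown constant $\phi$ cancels and the proposition follows.
\end{proof}

\begin{corollary}\label{C:weak}
$P_t\wk A$ in $L^2(\R)$ as $t\to\infty$, and the last assertion of Theorem~\ref{T:rad} holds.
\end{corollary}

\begin{proof}
Let $\tilde P_t(v)=\int_0^1P_t(v+y/\sqrt t)\,dy$. We claim that $\tilde P_t\to A$ locally in measure. If not, there are $\delta>0$, $t_n\to\infty$, and subsets $E_n$ of a bounded interval with $|E_n|>2\delta$, on which $|\tilde P_{t_n}-A|>\delta$. Remove from $E_n$ the points where the maximal function of $|P_{t_n}|^2$ exceeds $CM(q)/\delta$. The remaining sets have measure at least $\delta$, so some $v$ with $-v/4$ regular belongs to infinitely many of them. This contradicts Proposition~\ref{P:local}. The same argument proves the assertion about $\gamma$.

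As $\tilde P_t$ is bounded in $L^2$, it converges weakly to $A$. Finally, $P_t-\tilde P_t\wk0$.
\end{proof}

\section{Transport of the spectrum}\label{S:trans}

Throughout this section, $q$ is an $L^2$ solution and $t_n\to\infty$. We write $a$, $Z$, and $\mu$ for the spectral data of $q$. By Theorem~\ref{T:known}, there are Schwartz solutions $q_n$ so that $q_n(0)\to q(0)$ and $f_n:=q_n(t_n)$ satisfies $f_n-q(t_n)\to0$ in $L^2$. The sequence $f_n$ is equicontinuous, and $Z(f_n)\to Z$.

Our first goal is to show that cutting the line in space cuts the spectrum along a vertical line.

\begin{proposition}\label{P:cut}
Suppose $x_n/t_n\to-4k_0\in\R$ and $f_n(\cdot+x_n)\wk0$. Let $f_n^\pm=f_n1_{\{\pm(x-x_n)>0\}}$, and suppose that $a(\cdot;f_n^\pm)\to a_\pm$ and $Z(f_n^\pm)\to Z_\pm$. Then $Z_+$ and $\mu_{a_+}$ vanish on $\{\Re k>k_0\}$, while $Z_-$ and $\mu_{a_-}$ vanish on $\{\Re k<k_0\}$.
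\end{proposition}

\begin{proof}
We prove the first assertion, using only that $x_n+4t_n\Re k\to+\infty$ on $\{\Re k>k_0\}$. The second then follows from the symmetry $q\mapsto\bar q(-t,-x)$.

Fix $y$ so large that $q(0)1_{(y,\infty)}$ has mass less than $2\pi$, and let $a_y$ be its determinant. As $y\to\infty$, we have $a_y\to1$ and $\mu_{a_y}(\R)\to0$. Apply \eqref{T} to $q_n$ between $(0,y)$ and $(t_n,x_n)$, and put $F=e^{i\vartheta}Te_1$. Suppressing $n$, we have
\begin{equation}\label{F}
F=\frac{w_2^\circ u-e^{2i\vartheta}u_2^\circ w}{a(\cdot;f_n)}\qtq{and}F_1w_2-F_2w_1=w_2^\circ .
\end{equation}
The function $F$ is holomorphic on $\C_+$ and continuous up to $\R$, where $|F_1|^2+\eps|F_2|^2=1$.

In the quadrant $\Omega=\{\Re k>k_0,\ \Im k>0\}$ we have $e^{2i\vartheta}\to0$. By Lemma~\ref{L:weak}, $u\to a_-e_1$, $w\to a_+e_2$, and $a=a_-a_+$. With the maximum principle, this yields
\[
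F\to(a_y/a_+)\,e_1\qquad\text{locally uniformly on }\Omega.
\]
In particular, $a_y/a_+$ is holomorphic there. Letting $y\to\infty$ shows that $a_+$ has no zeros in $\Omega$.

Next let $\xi>\max\{k_0,0\}$. By \eqref{bound}, \eqref{area}, and \eqref{F}, Lemma~\ref{L:sub} gives $|F|\le e^{C\Im k}$ near $\xi$, uniformly for large $n$. Hence $|a_y|\le e^{C\Im k}|a_+|$, and \eqref{vague} gives $\mu_{a_+}\le\mu_{a_y}$ near $\xi$.

Finally, let $k_0<\xi<0$ and consider
\[
h=\frac{F_1w_2+F_2w_1}{F_1w_2-F_2w_1}=\frac{2F_1w_2}{w_2^\circ}-1.
\]
This is holomorphic in the second quadrant, where $w_2^\circ$ has no zeros. It satisfies $\Re h>0$ on the negative axis, because $|F_2w_1|<|F_1w_2|$ there. Also, $h\to1$ locally uniformly on $\Omega\cap\{\Re k<0\}$.

We claim that $\Re h\ge-C\Im k$ in a fixed half-disc at $\xi$. The five functions $u_1$, $w_2$, $u_1^\circ$, $w_2^\circ$, and $a(\cdot;f_n)$ have bounded norm in $\cN$. They therefore have a bounded number of zeros with $\Re k\le0$. Fix two compact intervals in $(k_0,0)$, one on each side of $\xi$ and not containing it. By the weak-type maximal inequality, each contains a point, depending on $n$, at which the maximal functions of the five measures are $O(1)$ and whose distance from the real parts of those zeros is $\gtrsim1$. Erect a rectangle on these two points, with a height in $[1,2]$ chosen so that the top is also at distance $\gtrsim1$ from the zeros.

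By \eqref{rep}, the five functions are bounded above and below on the three upper sides of this rectangle. By \eqref{Schur}, $u$, $w$, and $u^\circ$ are bounded there. Hence so is $h$, by \eqref{F}. The harmonic measure of these three sides is $O(\Im k)$ near $\xi$, which proves the claim.

On a half-disc of small radius $r$ at $\xi$, the harmonic function $\Re h+C\Im k$ is thus nonnegative. For large $n$, it exceeds $\frac12$ on the middle third of the arc. So it is $\gtrsim r^{-1}\Im k$ on the half-disc of radius $r/2$. Choosing $r$ small, we conclude that $\Re h>0$ there.

Consequently, neither $w_2$ nor $F_1$ vanishes in this half-disc. The first fact gives $\xi\notin Z_+$. We also have $|1/F_1|\le2|w_2/w_2^\circ|$ there, and $|1/F_1|\le1$ on the diameter. Lemma~\ref{L:sub} yields $|1/F_1|\le e^{C\Im k}$ near $\xi$, and in the limit $|a_+|\le e^{C\Im k}|a_y|$. Again \eqref{vague} gives $\mu_{a_+}\le\mu_{a_y}$ near $\xi$.

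We have shown that $\mu_{a_+}\le\mu_{a_y}$ on $(k_0,\infty)$. Now let $y\to\infty$.
\end{proof}

This proposition cannot tell whether an atom of $\mu$ stays localized, as a soliton does. The next one shows that it does not.

\begin{proposition}\label{P:atom}
Suppose $x_n/t_n\to-4k_0$ with $k_0>0$, and $q(t_n,\cdot+x_n)\wk\varphi$. Then $\mu_\varphi(\{k_0\})=0$.
\end{proposition}

\begin{proof}
Here we use the Jost functions of $q$ itself: $u_n,w_n$ at $(t_n,x_n)$, and $u^\circ,w^\circ$ at $(0,0)$. Let $a_\pm$ be given by Lemma~\ref{L:weak}. As $a=a_-a(\cdot;\varphi)a_+$, it suffices to show that $\mu_{a_-a_+}(\{k_0\})\ge\mu(\{k_0\})$.

Write $z=k-k_0$ and $\Theta=\exp\bigl(-\frac{i}{2z}k_0\,\mu(\{k_0\})\bigr)$. By \eqref{rep}, $|a|\lesssim|\Theta|$ on the half-disc $|z|<k_0/2$. Given linear functionals $\ell,\ell'$ of norm one on $\C^2$, put
\[
G_n=\ell(w^\circ)\,\ell'(u_n),\qquad H_n=\ell(u^\circ)\,\ell'(w_n),\qquad\theta_n=kx_n+2k^2t_n.
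\]
On this half-disc, $G_n$ and $H_n$ are uniformly bounded, and
\begin{equation}\label{div}
|G_n-e^{2i\theta_n}H_n|\le C_n|\Theta|.
\end{equation}
To see \eqref{div}, fix $n$ and approximate $q$ by Schwartz solutions. The matrices $e^{i\vartheta}T$ in \eqref{T} are unitary on the positive axis, so Lemma~\ref{L:sub} bounds them uniformly along the approximation.

We now cancel the large phase in \eqref{div}. The map $z\mapsto\tilde z=z/(1-z/t_n)$ preserves $\C_+$ and $|\Theta|$. Since $x_n+4k_0t_n=o(t_n)$,
\[
\Delta_n(z):=\theta_n(\tilde z)-\theta_n(z)\to4z^3
\]
uniformly on bounded sets. Consider
\[
S_n(z)=G_n(\tilde z)H_n(z)-e^{2i\Delta_n(z)}H_n(\tilde z)G_n(z)
\]
on the half-disc $|z|<k_0/4$. It is bounded uniformly in $n$. By \eqref{div}, $S_n/\Theta$ is bounded for each $n$. Moreover, $|\Theta|\gtrsim1$ on the boundary, except at $z=0$. By Lindel\"of's maximum principle, $|S_n|\le C|\Theta|$ with $C$ independent of $n$, $\ell$, and $\ell'$.

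Let $n\to\infty$, and then optimize over $\ell$ and $\ell'$ at each point. This gives
\[
|1-e^{8iz^3}|\,|u^\circ|\,|w^\circ|\,|u_\varphi(0)|\,|w_\varphi(0)|\,|a_-a_+|\lesssim|\Theta|.
\]
For any fixed potential, $|u(0)|\gtrsim_L|u_1(-L)|$ and $|w(0)|\gtrsim_L|w_2(L)|$ near $k_0$. Therefore
\[
|1-e^{8iz^3}|\,|h_La_-a_+|\lesssim_L|\Theta|,
\]
where $h_L\in\cN$ is the product of the determinants of the four tails of $q(0)$ and $\varphi$ beyond $\pm L$. The first factor is entire, so it contributes no atom to the limit in \eqref{vague}. We conclude that
\[
\mu_{a_-a_+}(\{k_0\})+\|h_L\|\ge\mu(\{k_0\}).
\]
As $\|h_L\|\to0$ when $L\to\infty$, the proof is complete.
\end{proof}

\section{Asymptotics in the $L^2$ norm}\label{S:main}

We now combine the weak limit found in Section~\ref{S:rad} with the transport of mass.

\begin{proof}[Proof of Theorems~\ref{T:rad} and~\ref{T:res}]
We keep the notation of Section~\ref{S:trans}. Pass to a subsequence so that $f_n$ has profiles $(Q^j,x_n^j)$ and $x_n^j/t_n\to v_j\in[-\infty,\infty]$. By Proposition~\ref{P:prof}, $Z=\sum Z(Q^j)$.

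Let $v=-4k_0$ be different from all the $v_j$. Then $f_n(\cdot+vt_n)\wk0$ by \eqref{prof}, so Proposition~\ref{P:cut} applies at $x_n=vt_n$ along further subsequences. By Lemmas~\ref{L:weak} and~\ref{L:add}, $\mu=\mu_{a_-}+\mu_{a_+}$ and $Z=Z_-+Z_+$.

Put $\varpi=\mu+\sum_{k\in Z}4\arg(k)\delta_k$. Proposition~\ref{P:cut} and Lemma~\ref{L:closed} give
\[
\liminf M(f_n^-)\ge\varpi(\Re k>k_0)\qtq{and}\liminf M(f_n^+)\ge\varpi(\Re k<k_0).
\]
By \eqref{trace}, $\varpi$ has total mass $M(q)$. So for all but countably many $v$, these are limits and equality holds. The image of $\varpi$ under $k\mapsto-4\Re k$ is $|A|^2dv+\sigma$. As the sequence $t_n$ was arbitrary,
\begin{equation}\label{massdist}
\int\chi\,|P_t|^2\,dv\to\int\chi\,|A|^2\,dv+\int\chi\,d\sigma
\end{equation}
for bounded continuous $\chi$.

Expanding the square and using Corollary~\ref{C:weak}, we obtain $\int\chi|P_t-A|^2\,dv\to\int\chi\,d\sigma$. The standard asymptotics for the free flow read
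\[
e^{it\partial^2}q_+=(2it)^{-1/2}e^{ix^2/4t}\hat q_+(\tfrac x{2t})+o_{L^2}(1)=t^{-1/2}e^{ix^2/4t}A(\tfrac xt)+o_{L^2}(1).
\]
Thus \eqref{E:rad} holds, and Theorem~\ref{T:rad} is proved.

We turn to the profiles. If $v<v_j$, then $Q^j$ is a profile of $f_n^+$. Applying Proposition~\ref{P:prof} and Lemma~\ref{L:weak} to that sequence gives $Z(Q^j)\le Z_+$ and $\mu_{Q^j}\le\mu_{a_+}$. By Proposition~\ref{P:cut}, both are carried by $\{-4\Re k\ge v\}$. The opposite inequality holds when $v>v_j$. Letting $v\to v_j$, we see that $Z(Q^j)$ and $\mu_{Q^j}$ are carried by the line $-4\Re k=v_j$. As $Q^j\ne0$, \eqref{trace} forces $v_j$ to be finite.

So $\mu_{Q^j}$ is at most an atom at $-v_j/4$. Lemma~\ref{L:bv} and Proposition~\ref{P:atom} exclude this. Hence $Q^j$ is a multisoliton, which proves (i) and (ii), and $\sum M(Q^j)=\mm(Z)$.

Free waves disperse, so $\|R(t)\|_{\ul}\to0$. The second claim in (iii) thus follows from \eqref{prof}. Also, $(q-R)(t_n,\cdot+x_n^j)\wk Q^j$, so \eqref{E:rad} with $\chi=1$ gives
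\[
\lim_{n\to\infty}\|r_n^J\|_{L^2}^2=\mu^s(\R)+\mm(Z)-\sum_{j\le J}M(Q^j).
\]
This proves (iii), and with it the conjecture when $\mu^s=0$.

Conversely, suppose $q(t_n)$ is asymptotic in $L^2$ to decoupled translates of fixed functions plus $e^{i\Phi}e^{it_n\partial^2}f$, for some real $\Phi$ and some $f\in L^2$. By \eqref{prof}, those functions are translates of distinct $Q^j$, so their total mass is at most $\mm(Z)$. The free wave has an absolutely continuous limiting distribution of mass in $x/t$. So the singular part of the limit in \eqref{massdist} has mass at most $\mm(Z)$, which means that $\mu^s=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:res}]
By Proposition~\ref{P:multi}, after relabeling each $Q^j$ is $Q_{k_j}$ up to translation and phase. Let $d$ metrize $L^2_\loc$. Choose $x_j(t)$ and $\phi_j(t)$ to minimize, up to an error $1/t$, the quantity
\[
\bigl|\tfrac xt+4\Re k_j\bigr|+d\bigl(q(t,\cdot+x),e^{i\phi}Q_{k_j}\bigr).
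\]
By Theorem~\ref{T:res}, the infimum tends to zero along a subsequence of every sequence of times, and hence as $t\to\infty$. The centers $x_j(t)$ separate because their velocities differ. The computation of $\|r_n^J\|_{L^2}$ above now applies as $t\to\infty$.
\end{proof}

It remains to show that both alternatives in Theorem~\ref{T:res} occur.

\begin{proof}[Proof of Theorem~\ref{T:ex}]
By \eqref{trace},
\[
\mu_q^s(\R)=M(q)-\mm(Z(q))-\int\frac{-2\log|a(\xi;q)|}{\pi\xi}\,d\xi.
\]
Both subtracted terms are lower semicontinuous, by Theorem~\ref{T:trace}, Lemma~\ref{L:bv}, and Fatou's lemma. So $\{\mu_q^s=0\}$ is a $G_\delta$ set. If $q$ has compact support, then $a$ is entire and \eqref{vague} gives $\mu_q^s=0$.

For the example, we use the B\"acklund transformation in the following form; see \cite{PSS} and \cite[\S2.4]{BP2}. Let $q\in\Schw$, let $z$ lie in the open first quadrant, and let $\eta\ne0$ solve \eqref{KN} with $\lambda=z$. Put
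\[
d=z|\eta_1|^2+\bar z|\eta_2|^2,\qquad G=\bar d/d,\qquad S=2i(z^2-\bar z^2)\eta_1\bar\eta_2/d.
\]
Then $G(Gq-S)\in\Schw$, and the matrix
\[
\mathcal B=\frac{\bar z}{z(\lambda^2-\bar z^2)}\begin{bmatrix}\lambda^2G-|z|^2&\frac i2\lambda S\\[1mm]\frac i2\lambda\bar S&\lambda^2\bar G-|z|^2\end{bmatrix}
\]
maps solutions of \eqref{KN} for $q$ to solutions for this new potential. If $\eta$ is a multiple of neither Jost solution, then $\eta_1/\eta_2\to0$ at $-\infty$ and $\eta_2/\eta_1\to0$ at $+\infty$. In that case $\mathcal Be_1\to e_1$ at $-\infty$ and $\mathcal Be_2\to e_2$ at $+\infty$, so $\mathcal Bu$ and $\mathcal Bw$ are the new Jost functions.

Starting from $q=0$, apply this transformation $N$ times, always with $z=1+\frac{im}{8N}$ and $\eta(0)=(1,1)$. Call the result $q_N$. At $x=0$, the matrix $\mathcal B$ has eigenvectors $(1,\pm1)$ with eigenvalues $\beta(\pm\lambda)$, where
\[
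\beta(\lambda)=\frac{\bar z}{z}\,\frac{\lambda-z}{\lambda-\bar z}.
\]
After $l$ steps, the Jost functions $u$ and $w$ at $x=0$ are therefore
\[
\tfrac12\beta(\lambda)^l(1,1)\pm\tfrac12\beta(-\lambda)^l(1,-1).
\]
At $\lambda=z$ these are not multiples of $(1,1)$, so the induction may continue.

We find that $a(k;q_N)=[\beta(\lambda)\beta(-\lambda)]^N$ is a Blaschke product with an $N$-fold zero at $z^2$. Hence $M(q_N)=8N\arg z\to m$. Moreover,
\[
\beta(\lambda)^N\to\exp\Bigl(-\frac{im}4\,\frac\lambda{\lambda-1}\Bigr)\qtq{and}a(k;q_N)\to\exp\Bigl(-\frac{im}2\,\frac k{k-1}\Bigr).
\]
The last function lies in $\cN$ and has measure $m\delta_1$.

Let $q$ be a weak limit of the $q_N$, and let $a_\pm$ be as in Lemma~\ref{L:weak}. Then $\mu_{a_-}+\mu_q+\mu_{a_+}=m\delta_1$. The limit of $\beta(-\lambda)^N$ is bounded below near $\lambda=1$. So $|a_-u_q(0)|$ and $|a_+w_q(0)|$ are bounded below near $k=1$, and by \eqref{bound} so are $|a_\pm|$. Thus $\mu_{a_\pm}$ have no atom at $1$, and $\mu_q=m\delta_1$. Since $M(q)\le m$, \eqref{trace} gives $Z(q)=\emptyset$.
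\end{proof}

\end{document}
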